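\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ol}{\overline}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}\newcommand{\fP}{\mathfrak P}\newcommand{\fq}{\mathfrak q}\newcommand{\ff}{\mathfrak f}
\newcommand{\sO}{\mathscr O}\newcommand{\cW}{\mathcal W}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
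\newcommand{\vp}{\varphi}\newcommand{\bvp}{\boldsymbol\varphi}\newcommand{\dbar}{\bar\partial}\newcommand{\om}{\omega}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\nr}{nr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\rec}{rec}

\title{Theta classes and the $p$-adic Kronecker limit formula for quartic CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic Kronecker limit formula conjectured by Betina and Hsieh for every ring class character of order at least three of a quartic CM field, at every odd totally split prime not dividing the conductor. The value at $s=0$ of the improved Katz $p$-adic $L$-function and the leading term of the complex $L$-function are the $p$-adic and the complex regulator of one element of the exterior square of a group of units. No Leopoldt hypothesis is needed. The main tool is an explicit reciprocity law for theta classes in the coherent cohomology of Hilbert modular surfaces.
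\end{abstract}
\maketitle

\section{Introduction}

\subsection{The conjectural limit formula}
Let $K$ be a CM field of degree $2d$, with maximal totally real subfield $F$ of discriminant $\Delta_F$. We identify $\C$ with $\C_p$. Let $\Sigma=\{\sigma_1,\dots,\sigma_d\}$ be a $p$-ordinary CM type, and $\Sigma_p$ the set of primes of $K$ it induces. Let $\chi\neq\mathbf 1$ be a ray class character of $K$ unramified at $p$, and $H/K$ the extension it cuts out. Katz \cite{Ka78} and Hida--Tilouine \cite{HT} attach to $(\chi,\Sigma)$ a $p$-adic $L$-function, whose cyclotomic restriction we denote by $L_\Sigma(s,\chi)$. The point $s=0$ lies outside the range of interpolation. Betina and Hsieh \cite[Theorem 1.1]{BH} split off the Euler factors that cause trivial zeros there. Assuming Leopoldt's conjecture for $F$, which holds if $d\le2$, they obtain
\[L_\Sigma(0,\chi)=\cL^*_\Sigma(0,\chi)\prod_{\fP\in\Sigma_p}(1-\chi(\ol\fP)),\]
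where $\cL^*_\Sigma$ is their improved $p$-adic $L$-function.

This value has a direct description. Let $A_\Sigma=\C^\Sigma/\Sigma(\fo_K)$, let $\Omega_{\Sigma,i}\,dz_i$ be a $p$-integral basis of its N\'eron differentials, and put $\Omega_\Sigma=\prod_i\Omega_{\Sigma,i}$. Let $\psi$ be a Hecke character with $\psi((\alpha))=\prod_i\sigma_i(\alpha)^{-1}$ on a ray. The interpolation formula \cite[(1.1)]{BH} gives
\begin{equation}\label{E:def}
\cL^*_\Sigma(0,\chi)=c_K\lim_{k}\frac{2^d\,\Gamma(k)^dL(0,\chi\psi^k)}{\Omega_\Sigma^k},\qquad
c_K=\frac{[\fo_K^\times:\fo_F^\times]}{2^d\sqrt{\Delta_F}}.
\end{equation}
Here $k$ runs through the factorials $n!$, the limit is $p$-adic, and $L$ has no archimedean factor. We take \eqref{E:def} as the definition. For the characters we treat, the existence of the limit will come out of the proof.

Let $\mathbf U\subset\mathbf H$ be the $\chi$-eigenspaces of $\fo_H^\times\otimes\Qbar\subset H^\times\otimes\Qbar$, so that $\dim\mathbf U=d$. Extend each $\sigma_i$ to $K^{\rm ab}$. For $\epsilon=u_1\wedge\dots\wedge u_d\in\bigwedge^d\mathbf U$, put
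\[\mathrm{Reg}_\infty(\epsilon)=\det(\log|\sigma_iu_j|),\qquad \mathrm{Reg}_{p}(\epsilon)=\det(\log_p\sigma_iu_j).\]
The ratio $\mathscr R_\Sigma(\chi)=\mathrm{Reg}_p(\epsilon)/\mathrm{Reg}_\infty(\epsilon)$ is independent of $\epsilon\ne0$. Its non-vanishing is the $\Sigma$-Leopoldt conjecture for $\chi$. Write $L^*(0,\chi)=\lim_{s\to0}s^{-d}L(s,\chi)$.

\begin{conj}[{\cite[Conjecture 4]{BH}}]
We have
\[\cL^*_\Sigma(0,\chi)=c_K\prod_{\fP\in\Sigma_p}\Bigl(1-\frac{\chi(\fP)^{-1}}{\mathrm N\fP}\Bigr)\cdot\mathscr R_\Sigma(\chi)\,L^*(0,\chi).\]
\end{conj}

The normalizing constant $c_K$ of the interpolation formula is not displayed in the conjecture as printed in \cite{BH}. Theorem~\ref{T:A} shows that it belongs there.

For $d=1$ this is Katz's $p$-adic Kronecker limit formula \cite{Ka76}; see \cite{SV} for recent extensions over imaginary quadratic fields. For $d>1$, B\"uy\"ukboduk and Sakamoto \cite{BS} derive formulas of this kind from the Rubin--Stark conjecture and a conjectural reciprocity law. Maksoud \cite{Ma} places them among the $p$-adic Stark conjectures for Artin motives. The unconditional results depend on elliptic units, which have no known analogue for $d>1$.

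\subsection{Statement of the main results}
From now on we assume:
\begin{align}
&\text{$d=2$, and $p$ is odd and splits completely in $K$;}\tag{A1}\\
&\text{$\chi$ is a ring class character of conductor $\ff$ prime to $p$, and $\chi^2\neq\mathbf 1$.}\tag{A2}
\end{align}
Every CM type is then $p$-ordinary. Let $\fP_i$ be the prime induced by $\sigma_i$, and put $e_i=1-\chi(\fP_i)^{-1}p^{-1}$.

\begin{thmA}\label{T:A}
There is an element $\epsilon_\chi\in\bigwedge^2_{\Qbar}\mathbf U$ such that
\[L^*(0,\chi)=\mathrm{Reg}_\infty(\epsilon_\chi),\qquad \cL^*_\Sigma(0,\chi)=c_K\,e_1e_2\,\mathrm{Reg}_p(\epsilon_\chi).\]
In particular the conjecture holds for $(K,\Sigma,\chi,p)$.
\end{thmA}

The field $K$ need not be Galois over $\Q$. There is no condition on class numbers, and $p$ may divide the order of $\chi$. Let $r_\Sigma(\chi)$ be the number of indices $i$ with $\chi(\ol\fP_i)=1$.

\begin{corA}\label{C:B}
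\textup{(i)} $\cL^*_\Sigma(0,\chi)\neq0$ if and only if the $\Sigma$-Leopoldt conjecture holds for $\chi$. This is the case for at least one $\Sigma$.

\textup{(ii)} $L_\Sigma(0,\chi)=c_Ke_1e_2(1-\chi(\ol\fP_1))(1-\chi(\ol\fP_2))\,\mathscr R_\Sigma(\chi)L^*(0,\chi)$.

\textup{(iii)} Suppose that $\chi(\ol\fP_1)=1\ne\chi(\ol\fP_2)$, and that the hypotheses \textup{(H1), (H2), (L)} of \cite{BH} hold. With the $\mathscr L$-invariant as in \cite[Theorem 1.2]{BH},
\[L_\Sigma'(0,\chi)=c_Ke_1e_2(1-\chi(\ol\fP_2))\,\mathscr L_\chi\,\mathscr R_\Sigma(\chi)L^*(0,\chi).\]
\end{corA}

Parts (ii) and (iii) give the leading term formula predicted in \cite{BS} and \cite[Conjecture 3]{BH} for $r_\Sigma(\chi)\le1$, in the normalization above. The corollary is immediate from Theorem~\ref{T:A}. For the last assertion of (i) we use the final proposition of \cite[Appendix]{BH}, and for (iii) we use \cite[Theorem 1.2]{BH}.

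\subsection{The method}
We replace elliptic units by coherent cohomology classes. Scale the norm form of $K/F$ so that it is negative at the $i$-th real place only. Its theta series give classes $\theta^{(i)}_k$ in $H^1$ of a Hilbert modular surface, of weight $1-k$ at that place and of weight $1$ at the other. The proof has three steps.
\begin{enumerate}
\item The coordinates of $\theta^{(i)}_0$ in a $\Qbar$-basis of $H^1$ are complex logarithms of elements of $\mathbf U$ (Propositions~\ref{P:beta} and~\ref{P:unit}). These elements are CM values of rational functions on the square of a Shimura curve.
\item As $k\to0$ in $\wh\Z$, the product of $\theta^{(i)}_k$ with a power of a partial Hasse invariant converges. Up to the factor $e_i$, the coordinates of the limit are the $p$-adic logarithms of the same units (Theorem~\ref{T:rec}).
\item Let $G_k$ be the Eisenstein series of weight $k$ with constant term $1$. The cup product of $\theta^{(1)}_k$, $G_k$ and $\theta_k^{(2)}$ computes $L^*(0,\chi)$ for $k=0$, and computes $\cL^*_\Sigma(0,\chi)$ in the limit (Proposition~\ref{P:RS}).
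\end{enumerate}

Step (1) is the kind of statement predicted by Horawa \cite{Ho}, following Harris, Prasanna and Venkatesh. Its analogue over $\Q$ is due to Viazovska \cite{Vi}, Duke--Li \cite{DL} and Ehlen \cite{Eh}. Our lift is a cohomological form of those of Borcherds \cite{Bo} and Bruinier \cite{Br}, built on Kudla's Green function \cite{Ku}. Valuations are controlled by degenerate Schwartz functions, as in \cite{YZZ}.

Step (2) is the heart of the paper. It combines Serre--Tate expansions, used as in \cite{Ka76,BDP,LZZ}, with the contraction property behind higher Hida theory \cite{BP,Gr}. In step (3), the use of the congruence $G_k\equiv1$ comes from \cite{DDP,CH,BH}.

\begin{Remark}
The conjecture is not proved here in general. A product of $d$ classes of weight one lies in the cohomology of the canonical bundle only if $d=2$. We also do not treat characters outside (A2), primes that are not split in $F$, or the second derivative when $r_\Sigma(\chi)=2$.
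\end{Remark}

Section~\ref{S:review} collects the geometric background, and \S\ref{S:theta} constructs the theta classes and the lift. The three steps occupy \S\S\ref{S:units}--\ref{S:RS}.

\subsection*{Notation and conventions}
A hat denotes finite adeles. A superscript $\fq$ or $p$ removes the components at that prime, and an idele is \emph{prime to $p$} if its $p$-component is $1$. The reciprocity map $\rec$ sends uniformizers to geometric Frobenius elements, as in \cite{BH}. The notation $\nu\gg0$ means that $\nu\in F$ is totally positive.

Let $K^1$ be the norm one torus of $K/F$. We give $[K^1]=K^1\backslash\wh K^1$ total mass one, and define a character $\xi$ of $[K^1]$ by
\[\xi(a/\bar a)=\chi(a)^{-1}\qquad(a\in\wh K^\times).\]
We put $\Sigma'=\{\sigma_1,\bar\sigma_2\}$ and $\fp_i=\fP_i\cap F$. On $\mathbf H$ we put
\[\ell_i=\log|\sigma_i(\cdot)|^2,\qquad \ell_{i,p}=\log_p\sigma_i(\cdot).\]

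The letter $k$ denotes $0$ or a large factorial. Limits in $k$ and the symbol $O(k)$ are $p$-adic. Thus $u^k=1+O(k)$ for every $p$-adic unit $u$. We write $a\sim b$ if $a/b$ is a $p$-adic unit. Finally, $\cW$ is the ring of integers of a large finite extension of $\Q_p$, with residue field $\mathbb F$.

\section{Review of Hilbert modular surfaces and Shimura curves}\label{S:review}

\subsection{Coherent cohomology}
Let $\Gamma\subset\SL_2(F)$ be a neat congruence subgroup, which we shrink when convenient. Let $Y=\Gamma\backslash\mathfrak H^2$, with coordinates $\tau_i$ of imaginary part $y_i$, and put $q^\nu=e^{2\pi\sqrt{-1}\,\mathrm{Tr}(\nu\tau)}$. Let $X$ be a smooth projective toroidal compactification with boundary $D$, and let $X^*$ be the minimal compactification. Write $\om^{a,b}$ for the line bundle of weight $(a,b)$, and $\om=\om^{1,1}$. Then $\Omega^2_X=\om^2(-D)$.

These objects are defined over $\Qbar$. If $\Gamma$ has level prime to $p$, then $X$ has a smooth model over $\cW$ with geometrically irreducible fibres, and the $q$-expansion principle holds \cite{Ra}. The partial Hasse invariants $h_1,h_2$ have weights $(p-1,0)$ and $(0,p-1)$, and $q$-expansion $1$. Let $h_{i,k}$ be the canonical lift of $h_i^{k/(p-1)}$ modulo $k$.

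Let $f\in H^1(Y,\om^{a,b})$, and let $f'$ be a compactly supported closed $(0,1)$-form of weight $(2-a,2-b)$. We put
\[\pair f{f'}=\int_Yf\wedge f'\wedge d\tau_1\wedge d\tau_2 .\]
Up to an algebraic $p$-adic unit, this integral induces Serre duality on $X$.

\begin{lm}\label{L:van}
Over $\Qbar$, $\cW$ or $\mathbb F$, every coherent sheaf on $Y$ has $H^2=0$. The same holds on $X^*\setminus\{\infty\}$ over $\Qbar$.
\end{lm}
\begin{proof}
The inclusion $Y\subset X$ is affine, so $H^3$ vanishes on $Y$, and it suffices to treat the restriction of a vector bundle $\mathscr E$ on $X$. On each fibre, $H^2(\mathscr E(nD))$ is dual to $H^0(\mathscr E^\vee\otimes\Omega^2(-nD))$, which is zero for large $n$. Now use Nakayama's lemma and let $n\to\infty$. The last assertion is Lichtenbaum's theorem for a non-complete surface \cite{Kl}.
\end{proof}

So $H^1$ is right exact. Over a field, if sections $s_1,\dots,s_n$ of $\om^{a,b}$ have only finitely many common zeros on $Y$, then
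\begin{equation}\label{E:span}
H^1(Y,\om^{a,b})=\sum_js_j\,H^1(Y,\sO).
\end{equation}

For each cusp $c$, fix $\gamma_c\in\SL_2(F)$ carrying $c$ to $\infty$. We take $\gamma_c$ integral at $p$ if the level is prime to $p$. Fix also a cut-off function $\rho_c$ equal to $1$ near $c$. For $g\in H^1(Y,\sO)$ and a holomorphic form $E$ of weight $(2,2)$ near $c$, put
\[\Res_c(g,E)=\pair g{E\,\dbar\rho_c}.\]
By Stokes' theorem,
\begin{equation}\label{E:res}
\sum_c\Res_c(g,E)=0\quad\text{if $E$ is a modular form on $\Gamma$.}
\end{equation}
The class $g$ comes from some $H^1(X,\sO(nD))$. If $E=\sum_{\nu\gg0}a_\nu q^\nu$, the residue is the Serre pairing of $g$ with the coboundary of $E$ in $H^1(X,\Omega^2(-nD))$. It is therefore a finite linear combination of the $a_\nu$, and makes sense for formal series. The coefficients of this combination are algebraic if $g$ is. They are $p$-adically bounded as $g$ runs through $H^1(Y_\cW,\sO)$.

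\subsection{Shimura curves and CM points}
Fix a $p$-unit $\lambda\in F^\times$ with $\sigma_1\lambda<0<\sigma_2\lambda$. Let $B=K\oplus Kj$ be the quaternion algebra with $j^2=-\lambda$ and $jw=\bar wj$. For $x=w+uj$ we have $\nr x=w\bar w+\lambda u\bar u$. Put
\[w_1=\sigma_1(w),\qquad u_1=|\sigma_1\lambda|^{1/2}\sigma_1(u).\]
The elements of totally positive norm act on the unit disc $\mathbb D$ through the matrices $\left(\begin{smallmatrix}w_1&u_1\\\bar u_1&\bar w_1\end{smallmatrix}\right)$. For a neat level $U$, let $S_U$ be the canonical model over $F$ of $B^\times_+\backslash\mathbb D\times\wh B^\times/U$. Let $P=[0,1]$ in the tower. We use the following facts, for which see \cite{Ca} and \cite[\S3.1, \S\S8.2--8.4]{YZZ}.

\smallskip\noindent\textbf{(S1)} Right translation by $\wh B^\times$ is defined over $F$. The point $P$ is defined over $K^{\rm ab}$, and $\rec(a)P=Pa$ for $a\in\wh K^\times$. Under $\sigma_2$, the tower and the point $P$ have a uniformization of the same shape. It is given by a quaternion algebra $K\oplus Kj'\subset\wh B$, with $j'\in\wh Kj$, which is split at $\sigma_2$ and definite at $\sigma_1$.

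\smallskip\noindent\textbf{(S2)} Suppose that $\fq$ splits in $K$ and that $U_\fq=\cR^\times$ for a maximal order $\cR\supset\fo_{K,\fq}$. Then $S_U$ has good reduction at $\fq$. The points $Ph$ with $h\in K_\fq^\times\wh B^{\fq\times}$ are canonical lifts of ordinary points, so reduction is injective on them. The Hecke correspondences at $\fq$ send the reduction of $Ph$ to reductions of points of $PhK_\fq^\times$.

For $\fq=\fp_1$, the residue disc of $y=Ph$ is a formal torus with origin $y$, compatibly with translations prime to $\fp_1$. Let $\mathsf q$ be a Serre--Tate coordinate, and let $y_\zeta$ be the point $\mathsf q=\zeta$. Let $\varpi$ be the idele equal to $p$ at $\fP_1$ and to $1$ elsewhere. The correspondence $T=U\varpi U$ satisfies
\begin{equation}\label{E:T}
Ty=(y\bar\varpi)+\sum_{\zeta^p=1}\bigl((y\varpi)_\zeta\bigr).
\end{equation}

\smallskip\noindent\textbf{(S3)} Suppose that $\fq$ does not split in $K$, and let $v\mid\fq$ be a place of $\Qbar$. Let $B'\supset K$ be the totally definite quaternion algebra with $\wh B'^{\fq}=\wh B^\fq$. For $x\in B_\fq^\times$, the map $h\mapsto Pxh$ on $\wh B^{\fq\times}$ extends to a continuous map $B'^\times\backslash\wh B'^\times\to S_U(\C_v)$. Its image meets $P\wh K^\times$ only if $x\in K_\fq^\times U_\fq$. This is the Lubin--Tate or \v Cerednik--Drinfeld uniformization, in which the stabilizer in $B_\fq'^\times\times B_\fq^\times$ of the local CM point is $K_\fq^\times$.

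\smallskip
Everything attached to $(\sigma_1,\lambda)$ has a counterpart attached to $(\sigma_2,-\lambda)$. Until \S\ref{S:RS} we write out only the first.

\begin{lm}\label{L:period}
Let $z$ be the coordinate of $\mathbb D$. In the completed local ring at $P$ over $\C=\C_p$, we have $\log\mathsf q=\Omega_1z$ for a constant $\Omega_1$. This constant and its counterpart $\Omega_2$ satisfy $\Omega_1\Omega_2\sim\Omega_\Sigma\Omega_{\Sigma'}/\pi^2$.
\end{lm}
\begin{proof}
Take a $p$-unit $\alpha\in K^\times$ such that $\alpha/\bar\alpha$ is not a root of unity. Translation by $\alpha$ fixes $P$, rotates $z$, and is an automorphism of the formal torus. So both $z$ and $\log\mathsf q$ linearize it, and they are proportional.

The differential $d\log\mathsf q$ generates the integral cotangent space at $P$. After unramified base change, the component through $P$ is a component of a unitary Shimura curve (\cite[\S4]{Ca}, \cite[\S\S3--4]{YZ}). The abelian fourfold at $P$ is, up to prime-to-$p$ isogeny, a product of two CM surfaces whose types differ at one real place. So it is $A_\Sigma\times A_{\Sigma'}$, with the action of $K$ possibly conjugated on one factor.

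The $\sigma_1$-part of its homology has a flat basis $e,e'$ coming from the two Betti lattices. The Hodge line at $z$ is spanned by $e'+cze$, with $c\sim1$. At $z=0$, the integral Lie algebra is generated by $e/\Omega_{\Sigma,1}$. The integral Hodge line is dual under the polarization to a summand of $\mathrm{Lie}\,A_{\Sigma'}$, so it is generated by $\Omega_{\Sigma',1}e'/2\pi\sqrt{-1}$. The Kodaira--Spencer isomorphism now gives $\Omega_1\sim\Omega_{\Sigma,1}\Omega_{\Sigma',1}/\pi$. The same argument applies to $\Omega_2$.
\end{proof}

\section{Theta classes and the singular theta lift}\label{S:theta}

\subsection{Binary theta series}
Schwartz functions are $\Qbar$-valued, and $\SL_2(\wh F)$ acts on them by the Weil representation. We call $\vp$ \emph{cuspidal} if $(\gamma\vp)(0)=0$ for all $\gamma\in\SL_2(F)$. We call $\vp\in\cS(\wh K)$ \emph{standard at $p$} if $\vp=\mathbf 1_{\fo_K\otimes\Z_p}\otimes\vp^p$. For $t\in\wh K^1$ put $(t\vp)(u)=\vp(t^{-1}u)$. This action commutes with $\SL_2$, so $\vp-t\vp$ is always cuspidal.

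The quadratic form $\lambda u\bar u$ gives the closed $(0,1)$-form
\[\theta_k(\vp)=\sum_{u\in K}\vp(u)\,(4\pi y_1\bar u_1)^ke^{-4\pi y_1|u_1|^2}q^{\lambda u\bar u}\;\dbar\log y_1\]
of weight $(1-k,1)$. We use the following termwise primitive:
\begin{equation}\label{E:prim}
a(y_1)q^\nu\,\dbar\log y_1=\dbar\Bigl(-q^\nu\int_{y_1}^\infty a(y)\frac{dy}y\Bigr).
\end{equation}
If $\vp$ is cuspidal, it gives a rapidly decreasing primitive $\theta^*_c$ of $\theta_k(\vp)$ near each cusp $c$. The form $\theta_k(\vp)-\dbar\sum_c\rho_c\theta^*_c$ has compact support, and we denote its class by $\theta_k(\vp)$ again. This class is $\SL_2(F)$-equivariant in $\vp$, and it pairs with all of $H^1(Y,\om^{1+k,1})$. By rapid decay, cup products of two such classes can be computed with the original forms.

Choose a locally constant character $\eta_1$ of $\wh K^1$ extending $\sigma_1|_{K^1}$. Put $\xi_k=\xi\eta_1^k$ and
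\[\theta^\xi_k(\vp)=\int_{[K^1]}\xi_k(t)\,\theta_k(t\vp)\,dt.\]
This is a finite sum, over representatives that can be taken prime to $p$ and independent of $k$. For such $t$ we have $\eta_1(t)\sim1$, so $\xi_k(t)\to\xi(t)$. Since
\begin{equation}\label{E:cusp}
\theta_k^\xi(\vp-t\vp)=(1-\xi_k(t)^{-1})\,\theta_k^\xi(\vp)
\end{equation}
and $\xi\ne1$, we may always assume that $\vp$ is cuspidal.

The definite form $w\bar w$ gives the holomorphic forms
\[\vartheta_n(\vp')=\sum_{w\in K}\vp'(w)\bar w_1^{\,n}q^{w\bar w},\qquad \vartheta'_n(\vp')=\sum_{w\in K}\vp'(w)w_1^nq^{w\bar w}\]
of weight $(1+n,1)$. For a character $\mu$ of $[K^1]$, put $\vartheta^\mu(\vp')=\int_{[K^1]}\mu(t')\vartheta_0(t'\vp')\,dt'$. Its coefficient of $q^{w\bar w}$ for $w\neq0$ is a non-zero constant times the product of the local integrals $\int\mu_\fq(t)\vp'_\fq(t^{-1}w)\,dt$.

\begin{lm}\label{L:gen}
Let $\vp'$ vary, with prescribed components at finitely many primes. If the forms $\vartheta^\mu(\vp')$ are not all zero, then finitely many of them have no common zero on $\mathfrak H^2$. The same holds for the forms $\vartheta_n(\vp')$.
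\end{lm}
\begin{proof}
The common zero set is stable under the subgroup of $\SL_2(F)$ fixing the prescribed components. This subgroup is dense in $\SL_2(\R)^2$, so the set is empty. The forms of a given level, normal in $\Gamma$, cut out a Zariski closed subset of $Y$. We conclude because $Y$ is noetherian.
\end{proof}

\subsection{The lift}
Let $\bvp\in\cS(\wh B)$ be cuspidal and bi-invariant under an open compact subgroup $U'$. Choose a neat $U\subset U'$ with
\[F^\times\cap\nr U\subset(F^\times\cap U')^2.\]
By Chevalley's theorem on units, this can be done without changing the level at a given prime.

Let $M\subset S_U\times S_U$ consist of the pairs of points lying on the same geometric component. Its complex points are the pairs $([z,h],[z',h'])$ with $\nr h=\nr h'$. For $x=w+uj$ put
\[r(x;z,z')=\frac{|u_1+w_1z'-\bar w_1z-\bar u_1zz'|^2}{(1-|z|^2)(1-|z'|^2)}.\]
This vanishes exactly when $z=xz'$. The theta kernel is
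\[\Theta=\sum_{x\in B}\bvp(h^{-1}xh')\,e^{-4\pi y_1r(x;z,z')}q^{\nr x}\;\dbar\log y_1 .\]
It is a closed $(0,1)$-form of weight $(2,2)$. The condition on $U$ ensures that it depends only on the point of $M$.

For $\nu\gg0$, let $Z(\nu,\bvp)$ be the divisor on $M$ whose pull-back to $\mathbb D^2$ is
\[\sum_{x\in B,\ \nr x=\nu}\bvp(h^{-1}xh')\,\{z=xz'\}.\]
For $x\in\wh B^\times$ of norm $\nu$, let $C_x\subset M$ be the image of the graph of translation by $x$. The divisor $Z(\nu,\bvp)$ is supported on these curves, and its multiplicity along every component of $C_x$ is $\bvp(x)+\bvp(-x)$. By (S1), it is defined over $F$, and the uniformization at $\sigma_2$ produces the same divisor.

Let $g\in H^1(Y,\sO)$, and let $N$ be large. Let $\Theta^*_{c,N}$ be the sum of the primitives \eqref{E:prim} of the terms of $\Theta$ at the cusp $c$, omitting the terms with $\nu\gg0$ and $\mathrm N\nu>N$. Define
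\[\Phi_g=\Bigl\langle g,\ \Theta-\dbar\sum_c\rho_c\Theta^*_{c,N}\Bigr\rangle,\qquad
Z_g=-\sum_c\Res_c\Bigl(g,\sum_{\nu\gg0}Z(\nu,\gamma_c\bvp)q^\nu\Bigr).\]
Here $g$ is represented by a smooth form on $X$ with values in some $\sO(nD)$. Near a cusp this form is $O(e^{C\sqrt{y_1y_2}})$, while the omitted terms sum to $O(e^{-\sqrt{Ny_1y_2}})$. So the integral converges. By Stokes' theorem it is independent of $N$ and of the representative.

\begin{prop}\label{P:lift}
There is an element $\Psi_g\in F(M)^\times\otimes\C$ with divisor $Z_g$ such that $\Phi_g-\log|\sigma_1\Psi_g|^2$ is locally constant. It can be chosen invariant under the diagonal action of $\wh F^\times$, and as a combination of functions whose zeros and poles lie on the support of $Z_g$. The coefficients can be taken algebraic if $g$ is. They can be taken $p$-adically bounded as $g$ runs through $H^1(Y_\cW,\sO)$.
\end{prop}
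\begin{proof}
The primitives enter $\Phi_g$ only through $\Theta^*_{c,N}\,\dbar\rho_c$, which has compact support in $Y$. The function $-\int_{y_1}^\infty e^{-4\pi yr}dy/y$ is $\log r$ plus a smooth function. Hence $\Phi_g$ has a logarithmic singularity along $Z_g$ and is smooth elsewhere.

We claim that $\Phi_g$ is pluriharmonic off $Z_g$. After an isometry of $B\otimes_{\sigma_1}\R$ we may compute at $z=z'=0$. There
\begin{align*}
\partial_z\partial_{\bar z}e^{-4\pi y_1r}=\partial_{z'}\partial_{\bar z'}e^{-4\pi y_1r}&=y_1\partial_{y_1}\bigl((1-4\pi y_1|w_1|^2)e^{-4\pi y_1|u_1|^2}\bigr),\\
\partial_z\partial_{\bar z'}e^{-4\pi y_1r}&=y_1\partial_{y_1}\bigl(4\pi y_1\bar w_1^2\,e^{-4\pi y_1|u_1|^2}\bigr),
\end{align*}
and the remaining derivative is the conjugate of the last. The expressions in parentheses are the terms of theta functions $\Theta'$ of weight $(2,2)$. So each mixed derivative of $\Phi_g$ has the form $\pair g{\dbar(\Theta'-\sum_c\rho_c\Theta'_{c,N})}$, where $\Theta'_{c,N}$ is the same truncation of $\Theta'$. This is zero by Stokes' theorem, which proves the claim.

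By the Poincar\'e--Lelong formula, $Z_g$ is homologically trivial. On a geometric component of $M$, its class is therefore $\mathrm{pr}_1^*A+\mathrm{pr}_2^*A'$, with $A$ and $A'$ of degree zero. As a correspondence, $Z_g$ then sends the canonical class to a non-zero multiple of $A$. On the other hand, each component of $Z_g$ is an \'etale correspondence, and sends the canonical class to a multiple of itself. So $A=0$ in $\Pic\otimes\,\C$, and likewise $A'=0$.

Thus $Z_g$ is a combination of principal divisors over $F$ supported on it. This gives $\Psi_g$, which we average over the finite group through which $\wh F^\times$ acts. The difference $\Phi_g-\log|\sigma_1\Psi_g|^2$ is pluriharmonic on a compact surface, so it is locally constant. The last two assertions follow from the corresponding properties of residues, because the torsion subgroup of $\Pic(M)$ is finite.
\end{proof}

\subsection{Evaluation at CM points}
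For $t,t'\in\wh K^1$, choose $a_1,a_2\in\wh K^\times$ with $a_1/\bar a_2=t$ and $a_1/a_2=t'$. The point $P(t,t')=(Pa_1,Pa_2)$ of $M$ is well defined modulo $\wh F^\times$.

Take $\bvp(w+uj)=\vp'(w)\vp(u)$, with $\vp$ cuspidal. No term of the kernel is then singular at $P(t,t')$. Setting $\bar z=z'=\bar z'=0$ gives $r=(u_1-\bar w_1z)\bar u_1$, and there is a similar formula in $z'$. Differentiating the kernel, we obtain
\begin{equation}\label{E:CM}
\begin{aligned}
\partial_z^k\Phi_g(P(t,t'))&=\pair{g\,\vartheta_k(t'\vp')}{\theta_k(t\vp)},\\
\partial_{z'}^k\Phi_g(P(t,t'))&=\pair{g\,\vartheta'_k(t'\vp')}{\theta_k(t\vp)}.
\end{aligned}
\end{equation}

\begin{lm}\label{L:disj}
In the situation of \textup{(S2)}, suppose that $\bvp=\mathbf 1_\cR\otimes\bvp^\fq$ is bi-invariant under $U$, and that $\bvp^\fq$ vanishes on $\wh K^\fq$. Then no curve $C_x$ with $\bvp(x)\ne0$ meets the residue bidisc of a point $(Pa_1,Pa_2)$, at any place above $\fq$.
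\end{lm}
\begin{proof}
Suppose it does. By (S2), the points $Pa_1a\kappa x^\fq$ and $Pa_2$ have the same reduction for some $a\in K_\fq^\times$ and $\kappa\in U^\fq$. They are then equal. So $x^\fq\in U^\fq\wh K^{\fq\times}U^\fq$, and $\bvp(x)=0$.
\end{proof}

\section{Modular construction of units}\label{S:units}

\subsection{Theta classes as logarithms}
The map $\ell_1:\mathbf H\to\C$ is injective. Indeed, let $c$ be the complex conjugation at $\sigma_1$. If $\ell_1(x)=0$, then $x+cx=0$ by Baker's theorem. But $cx$ lies in the $\chi^{-1}$-eigenspace and $\chi\neq\chi^{-1}$, so $x=0$.

Let $\mathbf V$ be the space of classes in $\varinjlim_\Gamma H^1(X_{\Qbar},\om(-D))$ that vanish near $D$. It carries an action of $\SL_2(F)$, and $\theta^\xi_0(\vp)\in\mathbf V\otimes\C$.

\begin{prop}\label{P:beta}
For each $\vp\in\cS(\wh K)$ there is a unique $\beta(\vp)\in\mathbf V\otimes_{\Qbar}\mathbf H$ such that
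\[\ell_1\beta(\vp)=\theta_0^\xi(\vp).\]
Moreover, $\ell_2\beta(\vp)$ is the class of a cuspidal theta form that is a multiple of $d\bar\tau_2$.
\end{prop}
\begin{proof}
Uniqueness follows from the injectivity of $\ell_1$. For existence, we may assume that $\vp$ is cuspidal. Let $f\in H^1(X_{\Qbar},\om)$, and choose $\mu$ with $\xi\mu\ne1$. By Lemma~\ref{L:gen} and \eqref{E:span}, after shrinking $\Gamma$ we can write
\begin{equation}\label{E:f}
f|_Y=\sum_jg_j\,\vartheta^\mu(\vp_j'),\qquad g_j\in H^1(Y_{\Qbar},\sO).
\end{equation}
Let $\Psi_j$ be the lift of $g_j$ for the function $\vp'_j(w)\vp(u)$. In $K^{{\rm ab}\times}\otimes\Qbar$, written additively, put
\begin{equation}\label{E:b}
b(f)=\sum_j\iint_{[K^1]^2}\xi(t)\mu(t')\,\Psi_j(P(t,t'))\,dt\,dt'.
\end{equation}
By (S1), $\rec(a)$ sends $P(t,t')$ to $P(ta/\bar a,t')$. Hence $b(f)\in\mathbf H$.

For $s\in\wh K^1$, the points $P(st,st')$ and $P(t,t')$ lie on the same component and have the same second coordinate. Since $\xi\mu\ne1$, the integral \eqref{E:b} kills locally constant functions. Proposition~\ref{P:lift} and \eqref{E:CM} therefore give
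\[\ell_1b(f)=\pair f{\theta_0^\xi(\vp)}.\]
It follows that $b$ is linear, so $b(f)=\pair f{\beta(\vp)}$ by Serre duality. Since $\ell_1$ is injective and $\ell_1\beta(\vp)$ vanishes near $D$, so does $\beta(\vp)$.

Finally, apply the same computation in the uniformization at $\sigma_2$. The divisors and the functions $\Psi_j$ do not change. We get $\ell_2b(f)=\pair f{\theta'}$, where $\theta'$ is the corresponding theta form of the quadratic space $Kj'$.
\end{proof}

\subsection{Valuations}
\begin{prop}\label{P:unit}
For all $f\in\mathbf V$ and all $\vp$, we have $\pair f{\beta(\vp)}\in\mathbf U$.
\end{prop}
\begin{proof}
Let $v$ be a finite place of $\Qbar$ above a prime $\fq$ of $F$. If $\xi_\fq\ne1$, then $\chi$ is non-trivial on the decomposition group, and $\ord_v$ vanishes on $\mathbf H$. So assume $\xi_\fq=1$.

Consider the space of those $\vp$ for which $\ord_v\pair f{\beta(\vp)}=0$ for all $f\in\mathbf V$. By the uniqueness of $\beta$, it is stable under $\SL_2(F)$, hence under $\SL_2(\wh F)$. It contains $\vp-t\vp$ for all $t\in K^1_\fq$. The space of $K^1_\fq$-coinvariants of $\cS(K_\fq)$ is an irreducible representation of $\SL_2(F_\fq)$. It therefore suffices to treat $\vp=\vp_\fq\otimes\vp^\fq$ for one non-zero function $\vp_\fq\geq0$ of our choice. By \eqref{E:cusp}, we may assume that $\vp^\fq$ is cuspidal.

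We take $\mu=1$, and give all the $\vp'_j$ in \eqref{E:f} a prescribed component $\vp'_\fq\ge0$. The class $f$ comes from $X^*$. So by Lemma~\ref{L:van} we can take $g_j\in H^1(X^*\setminus\{\infty\},\sO)$. Only the cusp $\infty$ then contributes to $Z_{g_j}$.

\smallskip\emph{Case (i): $\fq$ splits in $K$.} A maximal order $\cR\supset\fo_{K,\fq}$ equals $\fo_{K,\fq}\oplus(\cR\cap K_\fq j)$. We may thus take $\vp'_\fq\otimes\vp_\fq=\mathbf 1_\cR$. By Lemma~\ref{L:disj}, $\ord_v\Psi_j(P(t,t'))$ depends only on the component of $M$. Hence $\ord_vb(f)=0$.

\smallskip\emph{Case (ii): $\fq$ does not split in $K$.} Let $\vp_\fq$ be the characteristic function of the units, and let $\vp'_\fq$ be supported close to $0$. Then $\bvp_\fq$ is supported on a compact subset $C$ of $B_\fq^\times\setminus K_\fq^\times$, which is bi-invariant under $U_\fq$.

The sum \eqref{E:b} is a combination of terms $\Psi_j(\Delta,Pa)$. Here $\Delta$ is a divisor of degree zero on the component of $Pa$, supported on $P\wh K^\times$. Let $n_\Delta$ be the N\'eron function of $\Delta$ at $v$. It is locally constant off $\Delta$, and $n_\Delta(\mathrm{div}\,\phi)=\ord_v\phi(\Delta)$ for rational functions $\phi$.

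By strong approximation for $B^1$, the restriction of $Z(\nu,\bvp)$ to $S_U\times\{Pa\}$ is $\int_{\nr x=\nu}\bvp(x)(Pax^{-1})\,dx$, for a suitable Haar measure on $\wh B^1$. Hence
\[\ord_v\Psi_j(\Delta,Pa)=-\Res_\infty(g_j,E),\qquad E=\sum_{\nu\gg0}q^\nu\int_{x\in\wh B,\ \nr x=\nu}\bvp(x)\,n_\Delta(Pax^{-1})\,dx.\]

We claim that $E$ is a holomorphic modular form of weight $(2,2)$. Cut $C$ into cosets of $U_\fq$ and apply (S3). This writes $E$ as a finite sum of series
\[\sum_{\nu\gg0}\alpha(\nu)q^\nu\int_{x\in\wh B^\fq,\ \nr x=\nu}\bvp^\fq(x)\,n(a^\fq x^{-1})\,dx,\]
with $\alpha\in C_c^\infty(F_\fq^\times)$ and $n$ a locally constant function on $B'^\times\backslash\wh B'^\times$. We may assume that $\alpha$ is supported very near $\nr x_0$, for some $x_0\in B'^\times_\fq$. Then $\alpha$ is the fibre integral of a function $\bvp'_\fq$ supported very near $x_0$. Put $\bvp'=\bvp'_\fq\otimes\bvp^\fq$. The series becomes
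\[\int_{B'^1\backslash\wh B'^1a^\fq}n(hx_0)\sum_{x\in B'}\bvp'(h^{-1}xa^\fq)\,q^{\nr x}\,dh.\]
This is a combination of theta series of the definite algebra $B'$, which proves the claim.

The finitely many forms $E$ do not depend on the $g_j$. Before choosing the $g_j$, we shrink $\Gamma$ so that it fixes all these forms. Then \eqref{E:res} gives $\Res_\infty(g_j,E)=0$.
\end{proof}

\section{The explicit reciprocity law}\label{S:rec}

In this section $\vp$ is standard at $p$, and $\Gamma$ is sufficiently small, of level prime to $p$. We write $\fp=\fp_1$, $\fP=\fP_1$ and $t_0=\varpi/\bar\varpi$.

\begin{thm}\label{T:rec}
There are an integer $c$ and classes $a_k\in H^1(X_\cW,\om^{1-k,1}(-D))\otimes\fo_{\C_p}$ with the following properties.
\begin{enumerate}
\item The image of $a_k$ over $\C_p$ is $p^c\,\Omega_1^{-k}\theta^\xi_k(\vp)$.
\item For every $f\in H^1(X_\cW,\om)$,
\[\lim_k\pair f{h_{1,k}a_k}=p^ce_1\pair f{\ell_{1,p}\beta(\vp)}.\]
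The $k$-th term on the left is defined modulo $k$.
\end{enumerate}
\end{thm}

By \eqref{E:cusp}, we may assume that $\vp$ is cuspidal. We study the functional
\[\Lambda_k:H^1(Y_\cW,\om^{1+k,1})\to\C_p,\qquad \Lambda_k(f)=\Omega_1^{-k}\pair f{\theta^\xi_k(\vp)}.\]

\subsection{Serre--Tate expansions}
Let $\vp'$ be standard at $p$, and let $\Psi$ be the lift of $g$ for $\bvp=\vp'\otimes\vp$. We choose $U$ maximal at $\fp$, and so small that all the $\gamma_c\bvp$ are bi-invariant under it. For $(y,y')=P(t,t')$, put
\[L_0=\log_p\Psi(y,y'),\quad L_1=\frac1p\sum_{\zeta^p=1}\log_p\Psi(y_\zeta,y'),\quad L_2=\frac1p\sum_{\zeta^p=1}\log_p\Psi(y,y'_\zeta).\]

\begin{lm}\label{L:ST}
Let $t$ and $t'$ be prime to $p$. Then
\begin{align*}
\Omega_1^{-k}\pair{g\,\vartheta_k(t'\vp')}{\theta_k(t\vp)}&\longrightarrow L_0-L_1,\\
\Omega_1^{-k}\pair{g\,\vartheta'_k(t'\vp')}{\theta_k(t\vp)}&\longrightarrow L_0-L_2.
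\end{align*}
The left sides are bounded uniformly in $k>0$ and in $g\in H^1(Y_\cW,\sO)$.
\end{lm}
\begin{proof}
By \eqref{E:CM}, Proposition~\ref{P:lift} and Lemma~\ref{L:period}, the first expression is the value of $(\mathsf q\,d/d\mathsf q)^k\log\Psi(\cdot,y')$ at $\mathsf q=1$. By Lemma~\ref{L:disj}, each function occurring in $\Psi(\cdot,y')$ is a constant times an invertible integral power series $\phi$ in $\mathsf q-1$.

Write $\mathsf q\,d\log\phi/d\mathsf q=\int_{\Z_p}\mathsf q^x\,dm(x)$, with $m$ an integral measure. The $k$-th derivative of $\log\phi$ at $1$ is $\int x^{k-1}dm$. This is integral, and it tends to
\[\int_{\Z_p^\times}x^{-1}dm=\log_p\phi(1)-\frac1p\sum_{\zeta^p=1}\log_p\phi(\zeta).\]
The coefficients of $\Psi$ are bounded by Proposition~\ref{P:lift}. The second variable is treated in the same way.
\end{proof}

\subsection{Integrality of the theta classes}
Modulo $p$, the forms $\vartheta_k$ are divisible by a high power of $h_1$. So Lemma~\ref{L:ST} bounds $\Lambda_k$ only on a proper submodule. The next two lemmas show that this submodule is large enough.

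\begin{lm}\label{L:modp}
There are finitely many $p$-integral functions $\vp'_j$, standard at $p$, such that the forms $\vartheta_{p-1}(\vp'_j)$ have only finitely many common zeros on $Y_{\mathbb F}$.
\end{lm}
\begin{proof}
Let $Z$ be the common zero locus of all such forms in the prime-to-$p$ tower. It is stable under $\SL_2(\wh F^p)$. As in Lemma~\ref{L:gen}, it suffices to show that its image in $Y_{\mathbb F}$ is finite.

Let $Y^\flat$ be the surface obtained by replacing $\SL_2(\fo_{F,\fp})$ with the other maximal compact subgroup $\left(\begin{smallmatrix}\fo&\fp^{-1}\\\fp&\fo\end{smallmatrix}\right)\cap\SL_2$. Let $\Fr:Y_{\mathbb F}\to Y^\flat_{\mathbb F}$ be the partial Frobenius at $\fp$. Let $\vp''$ be the restriction of $\vp'$ to the elements divisible by $\ol\fP$. Comparing $q$-expansions gives
\[\vartheta_{p-1}(\vp')=h_1\vartheta_0(\vp')-\Fr^*\vartheta_0(\vp'')\quad\text{on }Y_{\mathbb F}.\]

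The forms $\vartheta_0(\vp'')$ have no common zero on $Y^\flat_{\mathbb F}$. To see this, rescale $\tau$ so that the lattice is self-dual at $p$. As $p$ is odd, the lattice has an orthogonal basis at $p$. So these forms include products of two unary theta series pulled back from Siegel theta constants by $p$-integral modular embeddings. Theta constants have no common zero in odd characteristic \cite{Mu}.

Hence $Z$ does not meet the divisor of $h_1$. The prime-to-$p$ Hecke orbit of an ordinary point is dense \cite[\S5]{Ch}, so $Z$ contains no ordinary point. Thus the image of $Z$ is a complete subvariety of the stratum $h_2=0$, $h_1\neq0$. This stratum is quasi-affine \cite{GO}, so the image is finite.
\end{proof}

\begin{lm}\label{L:Hecke}
Write $k=(m+1)(p-1)$. There is an operator $\mathbf T$ on $H^1(Y_\cW,\om^{1+k,1})$ such that $\Lambda_k\circ\mathbf T$ is a $p$-adic unit times $\Lambda_k$, and
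\[\mathbf T^mH^1(Y_{\mathbb F},\om^{1+k,1})\subset h_1^m\,H^1(Y_{\mathbb F},\om^{p,1}).\]
\end{lm}
\begin{proof}
We follow \cite{BP,Gr}. Since $\fp$ has degree one, the surface $Y_0$ of Iwahori level $\fp$ is finite and flat over both $Y$ and $Y^\flat$. It carries an isogeny $A^\flat\to A$. Write $\om^{1+k,1}=\om^{k-1,-1}\otimes\Omega^2$. Pull back to $Y_0$, apply the isogeny to the first factor, and take the trace of $2$-forms down to $Y^\flat$. This defines a map
\[\mathbf T_1:H^1(Y_\cW,\om^{1+k,1})\to H^1(Y^\flat_\cW,\om^{1+k,1}).\]
The integrality and the reduction of the underlying map of vector bundles can be checked on the ordinary locus.

The special fibre of $Y_0$ has two components. On one of them the isogeny is Frobenius, and it kills $\om^{k-1,-1}$. The other is $Y_{\mathbb F}$, mapping to $Y^\flat_{\mathbb F}$ by $\Fr$, and there the isogeny is Verschiebung. So over $\mathbb F$ we have
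\[\mathbf T_1f=\mathrm{Tr}_{\Fr}(h_1^{k-1}f).\]
Now $\Fr^*h_1=h_1^p$, and $k-1+n\ge(n+1)p$ for $0\le n<m$. Hence $\mathbf T_1$ sends multiples of $h_1^n$ to multiples of $h_1^{n+1}$ for $n<m$. Let $\mathbf T$ be $\mathbf T_1$ followed by the analogous map back to $Y$. The stated inclusion follows.

In characteristic zero, $\mathbf T$ is a unit times $p^{k-1}$ times the composite of the two traces. This composite is $p+1$ plus the double coset operator of $\mathrm{diag}(p,p^{-1})\in\SL_2(F_\fp)$, which is self-adjoint. The map $\theta_k^\xi$ factors through the coinvariants of $\cS(K_\fp)$ for a character of $K^1_\fp$. These form a principal series with Satake parameter $\xi_k(t_0)^{\pm1}$. So the eigenvalue on $\Lambda_k$ is a unit times
\[p^k\bigl(\xi_k(t_0)+2+\xi_k(t_0)^{-1}\bigr).\]
If $\fP^n=(\alpha)$, then $\eta_1(t_0)^n\sim\sigma_1(\alpha/\bar\alpha)\sim p^n$. Therefore $\xi_k(t_0)\sim p^k$, and the eigenvalue is a unit.
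\end{proof}

\begin{prop}\label{P:bdd}
The functionals $\Lambda_k$ are bounded uniformly in $k>0$.
\end{prop}
\begin{proof}
Let $\|\Lambda_k\|$ be the supremum of the values of $|\Lambda_k|_p$. We first check that it is finite. By Lemma~\ref{L:gen}, at some level depending on $k$, finitely many forms $\vartheta_k(\vp')$ generate $\om^{1+k,1}$ up to a power of $p$. Finiteness then follows from Lemmas~\ref{L:van} and~\ref{L:ST}.

Now take the functions $\vp'_j$ of Lemma~\ref{L:modp}. By Lemma~\ref{L:ST}, we have $|\Lambda_k|_p\le C$ on
\[N_k=\sum_j\vartheta_k(\vp'_j)\,H^1(Y_\cW,\sO),\]
with $C$ independent of $k$. Over $\mathbb F$ we have $\vartheta_k(\vp'_j)=h_1^m\vartheta_{p-1}(\vp'_j)$. By \eqref{E:span} and Lemma~\ref{L:Hecke}, the image of $\mathbf T^m$ therefore lies in $N_k$ modulo a uniformizer $\pi_\cW$. Hence
\[\|\Lambda_k\|=\|\Lambda_k\circ\mathbf T^m\|\le\max\bigl(C,\ |\pi_\cW|_p\|\Lambda_k\|\bigr),\]
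and so $\|\Lambda_k\|\le C$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:rec}}
Choose $c$ such that all the $p^c\Lambda_k$ are integral. By Lemma~\ref{L:van}, $H^1$ of $Y$ commutes with reduction modulo $p^n$. So $p^c\Lambda_k$ induces compatible functionals on the groups $H^1(X,\om^{1+k,1}/p^n)$. Serre duality over $\cW/p^n$ turns these into a class $a_k$ satisfying (1). By construction,
\[\pair f{h_{1,k}a_k}\equiv p^c\Lambda_k(f_k)\pmod k\]
for any lift $f_k\in H^1(Y_\cW,\om^{1+k,1})$ of $h_{1,k}f$.

To prove (2), we may assume that $f$ is algebraic, and we may multiply it by a fixed non-zero constant. Choose a character $\mu$ unramified at $p$ with $\xi\mu\neq1$ and $\mu(t_0)\ne1$. This is possible because $t_0$ is non-trivial in the infinite profinite group obtained from $[K^1]$ by dividing out the units at $p$. Put
\[a=\xi(t_0)=\chi(\fP)^{-1},\qquad b=\mu(t_0).\]

Write $f$ as in \eqref{E:f}, with the $\vp'_j$ standard at $p$. After scaling, this identity holds over $\cW$. We treat one term $g\,\vartheta^\mu(\vp')$. For $i=0,1,2$, let $A_i$ be the integral of $L_i$ against $\xi(t)\mu(t')$. By \eqref{E:b}, the contribution of our term to $\pair f{\ell_{1,p}\beta(\vp)}$ is $A_0$.

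\smallskip\emph{The lift of $h_{1,k}f$.} Write $\vartheta^\mu(\vp')$ as a finite sum over representatives $t'$ prime to $p$. Let $\vartheta_k^\mu$ and $\vartheta'^\mu_k$ be the same sums with $\vartheta_k$ and $\vartheta'_k$ in place of $\vartheta_0$. Let $\vp''$ be as in Lemma~\ref{L:modp}. Then $t_0\vp''$ is the restriction of $\vp'$ to the elements divisible by $\fP$. Modulo $k$, the $q$-expansions satisfy
\[\vartheta_k^\mu\equiv\vartheta^\mu(\vp')-\vartheta^\mu(\vp''),\qquad
\vartheta_k'^\mu\equiv\vartheta^\mu(\vp')-b^{-1}\vartheta^\mu(\vp'').\]
So $g\,(\vartheta_k^\mu-b\,\vartheta_k'^\mu)$ lifts $(1-b)h_{1,k}\,g\,\vartheta^\mu(\vp')$. By Lemma~\ref{L:ST},
\begin{equation}\label{E:lim}
\Lambda_k\bigl(g\,(\vartheta_k^\mu-b\,\vartheta_k'^\mu)\bigr)\longrightarrow(1-b)A_0-(A_1-bA_2).
\end{equation}

\smallskip\emph{The Euler factor.} Let $T^-=U\varpi^{-1}U$. The $\fp$-component of every $\gamma_c\bvp$ is the characteristic function $\mathbf 1_\cR$ of a maximal order. Pulling back $Z_g$ by $T\times1$ replaces it by $\mathbf 1_T*\mathbf 1_\cR$. Pulling back by $1\times T^-$ replaces it by $\mathbf 1_\cR*\mathbf 1_T$. These agree, since the spherical Hecke algebra is commutative. Hence $\Psi(Ty,y')$ and $\Psi(y,T^-y')$ differ by a locally constant function.

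Take $y=Pa_1\varpi^{-1}$ and $y'=Pa_2$. By \eqref{E:T},
\[Ty=(Pa_1t_0^{-1})+\sum_\zeta\bigl((Pa_1)_\zeta\bigr),\qquad
T^-y'=(Pa_2\varpi^{-1})+\sum_\zeta\bigl((Pa_2\bar\varpi^{-1})_\zeta\bigr).\]
So, up to a function of the component,
\[L_0(t/t_0,\,t'/t_0)+pL_1(t,t')=L_0(t/t_0,\,t')+pL_2(t,\,t'/t_0).\]
Integrating against $\xi(t)\mu(t')$ gives $abA_0+pA_1=aA_0+pbA_2$. Equivalently,
\[A_1-bA_2=(1-b)\frac apA_0.\]
The limit \eqref{E:lim} is therefore $(1-b)(1-a/p)A_0=(1-b)e_1A_0$. Summing over the terms of \eqref{E:f} and dividing by $1-b$ proves (2).\qed

\section{The Rankin--Selberg convolution and the proof of Theorem~\ref{T:A}}\label{S:RS}

\subsection{Eisenstein series}
A tilde marks the objects attached to $(\sigma_2,-\lambda)$. The map $\alpha\otimes\alpha'\mapsto(\alpha\alpha',\alpha\bar\alpha')$ identifies $K\otimes_FK$ with $K\oplus K$. Under it, the quadratic form $\lambda(u\bar u-\tilde u\bar{\tilde u})$ becomes a multiple of the determinant. Its isotropic vectors are the pure tensors.

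Let $\fo_\ff=\fo_F+\ff\fo_K$, and let $\phi$ be the characteristic function of $\wh\fo_\ff\otimes\wh\fo_\ff$. Write
\[\phi=\sum_r\vp_r\otimes\wt\vp_r,\]
with all factors standard at $p$. The lattice is self-dual up to scaling by an ideal $\mathfrak n$ prime to $p$. So $\phi$ is fixed by a maximal compact subgroup of $\SL_2(\wh F)$.

Let $G_k(\tau,s)$ be the Eisenstein series of weight $(k,k)$ attached to the spherical section for this subgroup. We normalize it so that its constant term at $\infty$ begins with $(y_1y_2)^s$. We have $G_0(\tau,s)=1+O(s)$ near $s=0$. For $k>0$,
\[G_k:=G_k(\tau,0)=1+\frac4{\zeta_F(1-k)}\sum_{\nu\in\mathfrak n,\ \nu\gg0}\sigma_{k-1}(\nu\mathfrak n^{-1})\,q^\nu .\]
The $p$-adic zeta function of a real quadratic field has a simple pole at $1$. So $k\,\zeta_F(1-k)$ has a non-zero limit, and for some fixed $c'$,
\begin{equation}\label{E:G}
G_k\equiv h_{1,k}h_{2,k}\pmod{p^{-c'}k}.
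\end{equation}

Regard $\psi$ as a character of $\wh K^\times$. For $a\in\wh K^\times$ and $\alpha\in K^\times$, put $\mathfrak a_\alpha=\{x\in F:x\alpha\in a\wh\fo_\ff\}$ and $\alpha^\Sigma=\sigma_1(\alpha)\sigma_2(\alpha)$. Define
\[E(a;k,s)=\psi(a)^{-k}|a|^{-s}\sum_{\alpha\in K^\times/F^\times}(\mathrm N\mathfrak a_\alpha)^{-k-2s}(\alpha^\Sigma)^{-k}|\alpha^\Sigma|^{-2s}.\]
This is a function on the finite group $\mathcal C=K^\times\wh F^\times\backslash\wh K^\times/\wh\fo_\ff^\times$. Define $\psi'$ and $E'$ in the same way for $\Sigma'$.

Take $a$ prime to $p$. Then $E(a;k,s)$ is the value of a series of the above type at the CM point of the lattice $a\fo_\ff$, up to the $k$-th power of a $p$-adic unit and the $s$-th power of a positive number. This point has ordinary reduction. From \eqref{E:G} and $G_0=1+O(s)$ we obtain
\begin{equation}\label{E:E}
E(a;0,s)=1+O(s),\qquad E(a;k,0)=(\Omega_\Sigma/\pi^2)^k\,(1+O(k)).
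\end{equation}
The same holds for $E'$, with $\Omega_{\Sigma'}$.

Unfolding the Tate integral of $\mathbf 1_{\wh\fo_\ff}$ gives
\begin{equation}\label{E:Tate}
\zeta_F(k+2s)\,\frac1{\#\mathcal C}\sum_{a\in\mathcal C}\chi(a)^{-1}E(a;k,s)=C_1\,L(s,\chi\psi^k),
\end{equation}
where $C_1\in\Q^\times$ is independent of $k$ and $s$. At a prime $\fq\mid\ff$, the non-units of $\fo_{\ff,\fq}$ contribute nothing. Indeed, they are stable under $\fo^\times_{\ff/\fq,\fq}$, on which $\chi$ is non-trivial.

\subsection{The cup product}
Fix one sufficiently small $\Gamma$ of level prime to $p$, and put
\[I_k(s)=\sum_r\bigl\langle\theta^\xi_k(\vp_r),\ G_k(\cdot,s)\,\wt\theta^\xi_k(\wt\vp_r)\bigr\rangle.\]
The integral is taken with the rapidly decreasing theta forms themselves.

\begin{prop}\label{P:RS}
There is a constant $C\in\Qbar^\times$ such that
\[I_0(0)=C\,L^*(0,\chi),\qquad
\frac{I_k(0)}{(\Omega_1\Omega_2)^k}=C\,(1+O(k))\,\frac{\Gamma(k)^2L(0,\chi\psi^k)}{\Omega_\Sigma^k}+O(k).\]
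\end{prop}
\begin{proof}
Unfold the Eisenstein series. The integral over the unipotent radical selects the isotropic vectors $(u,\tilde u)$. At each real place we use
\[\int_0^\infty y^s(4\pi y\bar u)^ke^{-4\pi y|u|^2}\frac{dy}y=\Gamma(k+s)\,u^{-k}(4\pi|u|^2)^{-s}.\]
We find that $I_k(s)$ is $C_2\,\Gamma(k+s)^2$ times the integral, against $\xi_k(t)\wt\xi_k(\tilde t)$ over $[K^1]^2$, of
\[\sum_{(u,\tilde u)}(u_1\tilde u_2)^{-k}\,|4\pi u_1\tilde u_2|^{-2s}\int_{\wh F^\times}\phi(xt^{-1}u,\,x\tilde t^{-1}\tilde u)\,|x|^{k+2s}\,d^\times x.\]
The sum runs over the isotropic lines, and $\wh\fo_F^\times$ has volume one. The constant $C_2$ is a rational multiple of the covolume of a lattice in $F\otimes\R$. So it is non-zero, algebraic, and independent of $k$ and $s$.

Write $(u,\tilde u)=(\alpha\alpha',\alpha\bar\alpha')$ with $\alpha,\alpha'\in K^\times/F^\times$. Then
\[u_1\tilde u_2=|\mathrm N\lambda|^{1/2}\alpha^\Sigma\alpha'^{\Sigma'}.\]
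By Hilbert's Theorem 90, we can write $(t,\tilde t)=(aa',a\bar a')$ with $aa'$ of norm one. The inner integral is then $\zeta_F(k+2s)\,\mathrm N(\mathfrak a_\alpha\mathfrak a'_{\alpha'})^{-k-2s}$. Moreover,
\[\xi_k(t)\wt\xi_k(\tilde t)=\chi(a)^{-1}\psi(a)^{-k}\psi'(a')^{-k}.\]
To see this, note that $t\tilde t=a/\bar a$. Note also that the character $\eta_1(t)\eta_2(\tilde t)\psi(a)\psi'(a')$ is trivial on rational points, so it has finite order.

Let $\mathcal G\subset\mathcal C^2$ be the image of the group of these pairs $(a,a')$. We have shown that
\[I_k(s)=\frac{C_2\,\Gamma(k+s)^2\zeta_F(k+2s)}{(4\pi)^{2s}|\mathrm N\lambda|^{k/2+s}}\cdot\frac1{\#\mathcal G}\sum_{(a,a')\in\mathcal G}\chi(a)^{-1}E(a;k,s)E'(a';k,s).\]

The group $\mathcal G$ surjects onto the first factor. It contains the pairs $(x/\bar x,1)$, on which $\chi$ is non-trivial because $\chi^2\ne\mathbf 1$. Suppose that $E$ and $E'$ are functions on $\mathcal C$ of the form $1+O(\delta)$. Then $EE'=E+(E'-1)+O(\delta^2)$, and so
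\[\frac1{\#\mathcal G}\sum_{\mathcal G}\chi(a)^{-1}E(a)E'(a')=\frac1{\#\mathcal C}\sum_{\mathcal C}\chi(a)^{-1}E(a)+O(\delta^2).\]

We apply this twice, using \eqref{E:E} and \eqref{E:Tate}. First take $k=0$ and $\delta=s$. Since $\Gamma(s)^2\zeta_F(2s)=O(1/s)$, we get the first formula with $C=C_1C_2$. Next take $s=0$ and $\delta=k$, after dividing $E$ and $E'$ by their periods. The functional equation gives $\Gamma(k)^2\pi^{-2k}\zeta_F(k)=O(1/k)$. Together with Lemma~\ref{L:period}, this gives the second formula, with the same $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:A}}
Put
\[\epsilon=\sum_r\pair{\beta(\vp_r)}{\wt\beta(\wt\vp_r)}\in\mathbf H\otimes_{\Qbar}\mathbf H.\]
By Proposition~\ref{P:unit}, applied to each factor, $\epsilon$ lies in $\mathbf U\otimes\mathbf U$.

We show that $\epsilon$ is alternating. By Proposition~\ref{P:beta}, both $\ell_1\beta(\vp_r)$ and $\ell_1\wt\beta(\wt\vp_r)$ are classes of theta forms that are multiples of $d\bar\tau_1$. So $(\ell_1\otimes\ell_1)\epsilon=0$. The symmetric part of $\epsilon$ is thus a binary quadratic form over $\Qbar$ that vanishes at $\ell_1$. If it were non-zero, $\ell_1|_{\mathbf U}$ would be proportional to a $\Qbar$-valued functional. This is impossible, since $\ell_1$ is injective and $\dim\mathbf U=2$.

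We therefore regard $\epsilon$ as an element of $\bigwedge^2\mathbf U$, identifying $u\wedge u'$ with $u\otimes u'-u'\otimes u$. By Propositions~\ref{P:beta} and~\ref{P:RS},
\[4\,\mathrm{Reg}_\infty(\epsilon)=(\ell_1\otimes\ell_2)\epsilon=I_0(0)=C\,L^*(0,\chi).\]

Let $a_{r,k}$ and $\tilde a_{r,k}$ be the classes given by Theorem~\ref{T:rec} for $\vp_r$ and $\wt\vp_r$, with a common exponent $c$. They are integral, so \eqref{E:G} gives
\[p^{2c}\frac{I_k(0)}{(\Omega_1\Omega_2)^k}=\sum_r\pair{a_{r,k}}{G_k\tilde a_{r,k}}\equiv\sum_r\pair{h_{1,k}a_{r,k}}{h_{2,k}\tilde a_{r,k}}\pmod{p^{-c'}k}.\]
The classes on the right lie in the cohomology of the fixed sheaf $\om(-D)$, taken modulo $k$. The torsion in $H^*(X_\cW,\om(-D))$ is finite. So after multiplication by a fixed power of $p$, these classes lift to characteristic zero. By Serre duality, Theorem~\ref{T:rec}(2) determines the limits of the lifts. We obtain
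\[\lim_k\frac{I_k(0)}{(\Omega_1\Omega_2)^k}=e_1e_2\,(\ell_{1,p}\otimes\ell_{2,p})\epsilon=e_1e_2\,\mathrm{Reg}_p(\epsilon).\]

By Proposition~\ref{P:RS}, the limit in \eqref{E:def} exists, and
\[\cL^*_\Sigma(0,\chi)=4c_KC^{-1}e_1e_2\,\mathrm{Reg}_p(\epsilon).\]
The element $\epsilon_\chi=4C^{-1}\epsilon$ has both of the required properties.\qed

\end{document}
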